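\documentclass[12pt,english]{smfart}

\usepackage[T1]{fontenc}
\usepackage[french,english]{babel}
\usepackage{smfthm}
\usepackage{amssymb}

\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Cp}{\mathbf{C}_p}
\newcommand{\Fpbar}{\overline{\mathbf{F}}_p}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\OC}{\mathcal{O}_C}
\newcommand{\ainf}{\mathbf{A}_{\mathrm{inf}}}
\newcommand{\atwo}{\mathbf{A}_2}
\newcommand{\bdr}{\mathbf{B}_{\mathrm{dR}}}
\newcommand{\UU}{\mathbf{U}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\bangk}{\mathcal{B}(G_K)}
\newcommand{\prcp}{\mathcal{C}(G_K)}
\newcommand{\qcp}{\mathcal{Q}(G_K)}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Mat}{\mathrm{M}}
\newcommand{\ind}{\operatorname{ind}}
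\newcommand{\diag}{\operatorname{diag}}
\newcommand{\haut}{\operatorname{ht}}
\newcommand{\ess}[1]{\lvert #1\rvert_{\mathrm{ess}}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}


\title{Quasi $\mathbf{C}_p$-representations and deformations of $\mathbf{C}_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\alttitle{Quasi-$\mathbf{C}_p$-repr\'esentations et d\'eformations de $\mathbf{C}_p$}

\subjclass{11F80; 11S20; 11S25; 14F30; 47S10}

\keywords{$p$-adic Hodge theory; almost $\mathbf{C}_p$-representations; Banach--Colmez spaces; Ax--Sen--Tate theorem; Fredholm operators; Sen theory}

\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We show that the Banach representations of a $p$-adic Galois group which agree with a power of $\mathbf{C}_p$ modulo $p^{31}$, up to finite modules, form an abelian category that is stable under extensions and has a dimension and a height. We also classify the small deformations of $\mathbf{C}_p^d$. Those of $\mathbf{C}_p$ fall into continuum many almost isomorphism classes.
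\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Let $K$ be a finite extension of $\Qp$, let $G_K$ be its absolute Galois group, and write $C=\Cp$. The category $\bangk$ of $\Qp$-Banach spaces with a continuous linear action of $G_K$ is not abelian, because a morphism need not have closed image. In \cite{Fo03}, Fontaine found an abelian subcategory that is large enough for $p$-adic Hodge theory. Two objects $X$ and $Y$ are \emph{almost isomorphic} if $X/V_1\simeq Y/V_2$ for some finite dimensional subrepresentations $V_1$ and $V_2$, and Fontaine's category $\prcp$ of \emph{almost $\Cp$-representations} consists of the objects almost isomorphic to some $C^d$. Like the Banach--Colmez spaces of \cite{Co02}, they have a dimension and a height. Berger proved in \cite{Be09} that the two cohomology spaces of a $B$-pair belong to $\prcp$, and Fontaine later showed in \cite{Fo20} that $\prcp$ is derived equivalent to the category of $G_K$-equivariant coherent sheaves on the Fargues--Fontaine curve. The corresponding result without Galois action is due to Le Bras \cite{LB18}.

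The position of $\prcp$ inside $\bangk$ is much less well understood. An extension of two almost $\Cp$-representations is one only if it is almost split (\cite{Fo03}), and Colmez, Gilles, Li and Nizio{\l} recently found that $\Ext^1(C,C)$ becomes infinite dimensional when all extensions are allowed (\cite[Appendix A]{CGLN}). The new extensions do not come from the curve, and the methods above say nothing about the morphisms between them. We prove here that Fontaine's structure theorem holds in a far larger category, which is stable under extensions and under small deformations, and we classify the small deformations of $C^d$.

Fix an integer $N\geq 31$. We say that $X\in\bangk$ is a \emph{quasi $\Cp$-representation} if there are an integer $d\geq 0$, an open subgroup $U$ of $G_K$ and a $U$-stable lattice $X^0\subset X$ such that the $U$-modules $X^0/p^N$ and $(\OC/p^N)^d$ are isomorphic up to finite modules. This means that their product has a $U$-stable subgroup whose two projections have finite kernels and cokernels. Let $\qcp$ be the full subcategory of $\bangk$ formed by these objects. Our main result is the following (Theorem \ref{main}).

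\begin{enonce*}{Theorem A}
\begin{enumerate}
\item Every morphism of $\qcp$ has closed image, and its kernel and cokernel belong to $\qcp$. In particular $\qcp$ is abelian.
\item The category $\qcp$ contains $\prcp$. It is stable under extensions in $\bangk$, under tensor products with finite dimensional representations, and under small perturbations of the action.
\item Fontaine's dimension and height extend to additive functions on $\qcp$.
\item If $X\in\qcp$, then the spaces $H^i(G_K,X)$ are finite dimensional.
\end{enumerate}
\end{enonce*}

The objects of $\qcp$ are given no analytic structure. What replaces it is the fact that an operator of $C$ which nearly commutes with $G_K$, modulo compact operators, is nearly analytic. Write $\ess{f}$ for the distance from a continuous $\Qp$-linear operator $f$ of $C$ to the compact operators, and $\rho$ for the Galois action on $C$. The number $\ess{\rho f-f\rho}$, defined in \S\ref{prelim}, measures in the same way the commutators of $f$ with the elements of $G_K$ close to $1$. We call \emph{Colmez operators} the linear branches of the additive analytic correspondences of \cite{Co02}; an explicit formula for them is given in \S\ref{colmez}. We prove the following analogue of the Ax--Sen--Tate theorem (Theorem \ref{ast}).

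\begin{enonce*}{Theorem B}
If $\ess{\rho f-f\rho}\leq p^{-n}$, then $\ess{f-F}\leq p^{29-n}$ for some Colmez operator $F$. The operators $f$ such that $\ess{\rho f-f\rho}=0$, taken modulo compact operators, form a skew field in which the Colmez operators are dense.
\end{enonce*}

The completion of Colmez's skew field can therefore be read off from the Banach representation $C$. The constant $29$ is certainly not optimal; what matters is that it does not depend on $K$.

Our last result measures how much larger $\qcp$ is than $\prcp$. Let $H\subset G_K$ be the subgroup fixing the cyclotomic $\Zp$-extension of $K$, and write $G_K=H\rtimes\gamma^{\Zp}$. If $A$ is an operator of $C^d$ of norm $<1$ that commutes with $H$, let $C_A$ be the space $C^d$ on which $H$ acts as usual and $\gamma$ acts by $(1+A)\gamma$. The following is Theorem \ref{def}.

\begin{enonce*}{Theorem C}
There are $\eps>0$ and a non-separable Banach space $\TT$ of $H$-equivariant operators of $C$, isomorphic to $\Ext^1_{\bangk}(C,C)$, with the following properties.
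\begin{enumerate}
\item Every continuous $\Qp$-linear action of $G_K$ on $C^d$ at distance $\leq\eps^2$ from the usual one is isomorphic to $C_A$ for some $A\in\Mat_d(\TT)$ of norm $\leq\eps$.
\item For two such matrices, $\Hom_{\bangk}(C_A,C_B)$ is the space of matrices $\Lambda$ over $K$ such that $\Lambda A=B\Lambda$.
\item The $C_A$, for $A\in\TT$ of norm $\leq\eps$, are quasi $\Cp$-representations of dimension $1$ and height $0$, and they fall into $2^{\aleph_0}$ almost isomorphism classes.
\end{enumerate}
\end{enonce*}

In $\prcp$, by contrast, all the objects of dimension $1$ are almost isomorphic. For $A\in\Mat_d(K)$ the action on $C_A$ is semilinear, and one finds the representations classified by Sen \cite{Se80}. Theorem C is thus a version of Sen's theory with infinitely many Sen operators, subject to no relation.

The proof of Theorem B starts from an idea that goes back to \cite{Fo03}: an equivariant endomorphism of $C$ can be detected, through local duality, by its effect on the extensions of $C$ by $\Qp(1)$. Modulo $p^n$, this loses a power of $p$ that grows with the ramification of the base field. We remove the loss by a volume argument. Our only analytic input is the fundamental lemma of \cite{CF00} and \cite{Co02}, together with a quantitative complement proved by Colmez's method. The author of \cite{Fo03} deduces his structure theorem from the same lemma; we obtain Theorem A by Gaussian elimination over the skew field of Theorem B, arranged so that no precision is lost.

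In \S\ref{prelim} we collect what we need about essential norms and the cohomology of $\OC$, and in \S\ref{colmez} we study the Colmez operators. Theorems B, A and C are proved in \S\ref{secast}, \S\ref{secmain} and \S\ref{secdef} respectively. An appendix contains a lemma of linear algebra.

\section{Essential norms and the Galois cohomology of $\OC$}\label{prelim}

The valuation $v$ of $C$ is normalized by $v(p)=1$. Banach spaces are over $\Qp$, and an \emph{operator} is a continuous $\Qp$-linear map. A \emph{lattice} $X^0$ of $X$ is a bounded open $\Zp$-submodule; it is the $p$-adic completion of a free module. We always use the norm with values in $p^{\ZZ}\cup\{0\}$ whose unit ball is a chosen lattice, and on $C^d$ we choose $\OC^d$. Every closed subspace is then the image of a projection of norm $\leq1$ (see \cite[\S10]{Sc02}). An operator $F$ is \emph{Fredholm} if its kernel and cokernel are finite dimensional, or equivalently if it is invertible modulo compact operators. We then write $F^{-1}$ for an inverse modulo operators of finite rank. The index $\ind F=\dim\ker F-\dim\operatorname{coker}F$ is additive under composition and invariant under compact perturbations (the Riesz theory needed for this is in \cite{Ser62}).

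A \emph{germ} from $X$ to $Y$ is a family $f=(f_g)_{g\in U}$ of operators, indexed by an open subgroup $U$ of $G_K$ which we allow ourselves to shrink, such that $g\mapsto f_g(x)$ is continuous for every $x\in X$. Such a family is bounded, by the Banach--Steinhaus theorem. Germs are added and composed index by index. An operator is a constant germ, and the action of $G_K$ on $X\in\bangk$ is a germ $\rho_X$. We write $\rho$ for $\rho_{C^d}$. The \emph{essential norm} $\ess{f}\in p^{\ZZ}\cup\{0\}$ is defined by requiring that $\ess{f}\leq p^{-n}$ if and only if there are an open subgroup $U$ and a finite set $S\subset Y$ such that
\[ f_g(X^0)\subset S+p^nY^0\quad\text{for all }g\in U. \]
We write $f\sim f'$ if $\ess{f-f'}=0$.

\begin{lemm}\label{essn}
\begin{enumerate}
\item The essential norm is ultrametric and submultiplicative. It does not change if a lattice is replaced by a sublattice of finite index.
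\item An operator $f$ with $\ess{f}\leq p^{-n}$ is the sum of an operator of finite rank and an operator of norm $\leq p^{-n}$. In particular $f\sim0$ if and only if $f$ is compact.
\item If $F$ is Fredholm and $f$ is an operator with $\ess{f-F}\ess{F^{-1}}<1$, then $f$ is Fredholm, $\ind f=\ind F$ and $\ess{f^{-1}}=\ess{F^{-1}}$.
\end{enumerate}
\end{lemm}

\begin{proof}
If $h_g(X^0)\subset S+p^mY^0$ and $f_g(Y^0)\subset S'+p^nZ^0$, then $f_gh_g(X^0)\subset f_g(S)+p^mS'+p^{m+n}Z^0$. The union of the $f_g(S)$ is compact, hence finite modulo $p^{m+n}Z^0$. This proves submultiplicativity. Between a lattice and a sublattice of finite index the identity has essential norm $\leq1$ in both directions, and (1) follows. For (2), write $f=\pi f+(1-\pi)f$ with $\pi$ a projection of norm $\leq1$ onto the span of $S$. For (3), part (2) gives $F^{-1}f\sim1+b$ with $\|b\|<1$.
\end{proof}

Cohomology is always continuous cohomology. If $f$ is an additive map between Galois modules, we set $g(f)=g\circ f\circ g^{-1}$, and $\partial f$ denotes the cocycle $g\mapsto g(f)-f$. Groups of additive maps carry the topology of pointwise convergence. The next lemma is an argument of Tate \cite[\S2]{Ta76}.

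\begin{lemm}\label{nak}
Let $X^0$ be a lattice stable under an open subgroup $U$, and let $M$ be a $\Zp$-submodule of $H^i(U,X^0)$. A finite family which generates $M/pM$ generates $M$. In particular $M=pM$ implies $M=0$.
\end{lemm}

\begin{proof}
Let $z_1,\dots,z_r$ be cocycles representing the family, and let $x_0$ represent a class of $M$. We find inductively cocycles $x_k$ representing classes of $M$, scalars $a_{kj}\in\Zp$ and cochains $b_k$ such that $x_k=\sum_ja_{kj}z_j+px_{k+1}+\partial b_k$. Then $x_0=\sum_j(\sum_kp^ka_{kj})z_j+\partial(\sum_kp^kb_k)$.
\end{proof}

Let $L$ be a finite extension of $K$ and let $L_\infty$ be its cyclotomic $\Zp$-extension. We use three classical facts. If $x\in C$ is fixed by $G_L$ modulo $p^n\OC$, then $x\in L+p^{n-2}\OC$ (Ax \cite{Ax70}). The space $H^1(G_L,C)$ is the $L$-line spanned by the logarithm of the cyclotomic character (Tate \cite[\S3]{Ta67}). If $M'\supset M$ are finite extensions of $L_\infty$, then $\operatorname{Tr}_{M'/M}(\OO_{M'})$ contains the maximal ideal of $\OO_M$ (\emph{ibid.}). Uniform bounds like the following are known; see for instance \cite[\S4]{BSSW}.

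\begin{prop}\label{coh}
The $\OO_L$-module $p^2H^1(G_L,\OC)$ is free of rank $1$. For all $n\geq1$ and $i\geq0$, the $\OO_L$-module $p^3H^i(G_L,\OC/p^n)$ is cyclic, and $pH^2(G_L,\OC/p^n)=0$.
\end{prop}

\begin{proof}
The groups $G_L$ and $G_{L_\infty}$ have $p$-cohomological dimension $2$ and $\leq1$. There is therefore nothing to prove for $i\geq3$, and $H^2(G_L,\OC/p^n)$ is a quotient of $H^1(G_{L_\infty},\OC/p^n)$, which is killed by $p$ by the third fact. It follows that $pH^2(G_L,\OC)=p^2H^2(G_L,\OC)$, and this group is zero by Lemma \ref{nak}.

By Ax's theorem, $p^2H^0(G_L,\OC/p^n)\subset\OO_L/p^n$. This settles the case $i=0$ and shows that the torsion of $H^1(G_L,\OC)$ is killed by $p^2$. Hence $p^2H^1(G_L,\OC)$ is a nonzero $\OO_L$-submodule of the line $H^1(G_L,C)$. It is not the whole line by Lemma \ref{nak}, so it is free of rank $1$. Since $p$ kills $H^2(G_L,\OC)$, the module $p^3H^1(G_L,\OC/p^n)$ is contained in its image.
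\end{proof}

\begin{coro}\label{coinv}
For every open subgroup $U$, we have $p\OC\subset\sum_{g\in U}(g-1)\OC+p^2\OC$.
\end{coro}

\begin{proof}
We may take $U=G_L$ with $\mu_{p^2}\subset L$. By local Tate duality, the group of coinvariants of $\OC/p^2$ is then isomorphic to $H^2(G_L,\OC/p^2)$.
\end{proof}

The lattice $\Lambda_L=\log\OO_L^\times$ of $L$ is not bounded independently of $L$, but its volume is.

\begin{lemm}\label{vol}
Let $w\in L$ and $y\in\OO_L$. If $w\OO_L\subset\Lambda_L$, then $v(w)\geq0$. If $w\OO_L\subset\Lambda_L+y\Lambda_L$, then $v(w)\geq-2$.
\end{lemm}

\begin{proof}
Put $q=p^{[L:\Qp]}$ and normalize the Haar measure of $L$ so that $w\OO_L$ has volume $q^{-v(w)}$. The group $\Lambda_L/p^2\OO_L$ is a quotient of $\OO_L^\times/(1+p^2\OO_L)$, so it has order $\leq q^2$. The group $(\Lambda_L+y\Lambda_L)/p^2\OO_L$ is a quotient of its square. The volumes of $\Lambda_L$ and $\Lambda_L+y\Lambda_L$ are therefore at most $1$ and $q^2$.
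\end{proof}

\section{Colmez operators and the fundamental lemma}\label{colmez}

Let $\ainf=W(\OC^\flat)$ and let $\theta:\ainf\to\OC$ be Fontaine's map. Fix $\epsilon=(1,\zeta_p,\dots)\in\OC^\flat$, so that $\xi=([\epsilon]-1)/([\epsilon^{1/p}]-1)$ generates $\ker\theta$, and put $\atwo=\ainf/\xi^2$. This is a lattice of $\bdr^+/t^2$. For every $n$ we have an exact sequence
\[ 0\to\OC/p^n\xrightarrow{\ \xi\ }\atwo/p^n\xrightarrow{\ \theta\ }\OC/p^n\to0, \]
which is equivariant for the open subgroup fixing $\xi$ modulo $p^n$.

Let $\UU=\{u\in\OC^\flat\mid u^{(0)}\in1+p^2\OC\}$. The map $u\mapsto p^{-2}\log u^{(0)}$ gives an exact sequence $0\to\Zp(1)\to\UU\to\OC\to0$, and we fix a $\Zp$-linear section $s$ of it. Let $\kappa=\partial s$, a cocycle with values in $\Hom(\OC,\Zp(1))$. If $y\in\OO_L$, then $g\mapsto\kappa_g(y)$ is on $G_L$ the Kummer cocycle of $\exp(p^2y)$. If $u\in\UU$, then $[u]\in1+p^2\ainf+\xi\ainf$, so that $\log[u]\in\atwo$. The map $\ell(x)=\log[s(x)]$ from $\OC$ to $\atwo$ satisfies
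\[ \theta(\ell(x))=p^2x\quad\text{and}\quad\partial\ell=\xi\cdot(\zeta_p-1)\kappa, \]
where we use $\epsilon$ to identify $\Zp(1)$ with $\Zp$.

For $z=\sum_{j=1}^hb_j\otimes\alpha_j\in\atwo\otimes_{\Zp}\OC$, put
\[ \Phi_z(x)=\sum_jb_j\,\ell(\alpha_jx)\quad\text{and}\quad\delta(z)=\sum_j\theta(b_j)\alpha_j. \]
The map $\theta\circ\Phi_z$ is multiplication by $p^2\delta(z)$. If $g$ fixes the $b_j$ and the $\alpha_j$ modulo $p^n$, then
\begin{equation}\label{dphi}
(\partial\Phi_z)_g(x)\equiv\xi\cdot(\zeta_p-1)\sum_j\theta(b_j)\kappa_g(\alpha_jx)\pmod{p^n\atwo}.
\end{equation}
If $\delta(z)=0$, then $\Phi_z=\xi F_z$ for a map $F_z:\OC\to\OC$. A \emph{Colmez operator} is a $\Qp$-multiple of such an $F_z$. These operators of $C$ form a $\Qp$-vector space, which contains multiplication by any $\lambda\in C$ (take $z=\xi\lambda\otimes1$ for $\lambda\in\OC$). This space is separable for the operator norm, because $(\atwo\otimes\OC)/p^n$ is countable.

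\begin{prop}\label{fl}
Let $F$ be a Colmez operator. Then $\rho F\sim F\rho$. Moreover, either $F$ has finite rank, or $F$ is Fredholm of index $0$ and $\ess{F}\ess{F^{-1}}\leq p$.
\end{prop}

\begin{proof}
We may assume that $F=F_z$. The first assertion follows from \eqref{dphi}, since $\kappa_g$ has values in $\Zp$. Let
\[ Y=\{(x,u_1,\dots,u_h)\in\OC\times\UU^h\mid u_j^{(0)}=\exp(p^2\alpha_jx)\}, \]
which is an extension of $\OC$ by $\Zp(1)^h$. Define $\psi:Y\to\OC$ by $\xi\psi(x,u)=\sum_jb_j\log[u_j]$, so that $F$ is the composite of $\psi$ with a section of $Y\to\OC$. The strong form of the fundamental lemma (\cite{Co02}; see also \cite{Pl16}) states that $\psi:Y[1/p]\to C$ either has finite rank, or is surjective with a kernel of dimension $h$. In the first case $F$ has finite rank. In the second it is Fredholm of index $0$, and it remains to prove the inequality. As in \cite{Co02}, we approximate $\psi$ by algebraic functions.

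Let $\overline R$ be the integral closure of $R=C\langle x\rangle$ in an algebraic closure of its fraction field. Let $\Omega$ be the set of $C$-algebra maps $\overline R\to C$, and endow $\overline R$ with the spectral norm $|\phi|_{\mathrm{sp}}=\sup_{y\in\Omega}|y(\phi)|$. Fix $y_0\in\Omega$ with $y_0(x)=0$. Let $\mathbf u_j=(\mathbf u_j^{(m)})_{m\geq0}$ be the system of $p^m$-th roots of $\exp(p^2\alpha_jx)$ in $\overline R$ such that $y_0(\mathbf u_j^{(m)})=1$. Each $y\in\Omega$ gives a point $(y(x),y(\mathbf u_1),\dots,y(\mathbf u_h))$ of $Y$, and we call $P$ the set of these points.

We first check that $P$ is a closed $\Zp$-submodule of $Y$ which maps onto $\OC$. The equations $z_j^{p^m}=\exp(p^2\alpha_jx)$ define a commutative affinoid group $\GG_m$, finite \'etale over the unit disc, and $Y=\varprojlim\GG_m(C)$. The identity component $\GG_m^0$ maps onto the disc, so that $\GG_m(C)/\GG_m^0(C)$ is killed by $p^m$. Since $\overline R$ is a domain and $y_0$ gives the origin, the map $\OO(\GG_m)\to\overline R$ defined by the $\mathbf u_j^{(m)}$ factors through $\OO(\GG_m^0)$. It is injective on this ring, which is a domain finite over $R$. As $\overline R$ is integral over $\bigcup_m\OO(\GG_m^0)$, which is integral over $R$, we find that $P=\varprojlim\GG_m^0(C)$ and that $P$ maps onto $\OC$. Thus $P$ is an intersection of subgroups containing the $p^mY$, which proves our claim. In particular $P\to\OC$ has a $\Zp$-linear section $s'$. The operator $F'=\psi\circ s'$ differs from $F$ by an operator of finite rank, and $\psi(P)=F'(\OC)+T$ where $T$ is a finitely generated $\Zp$-module.

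We next show that $\psi(P)$ is a dense subgroup of a disc $\lambda\OC$ with $\lambda\neq0$. The $p$-adic completion $S$ of the unit ball of $\overline R$ is a perfectoid $\OC$-algebra, so $\xi$ generates the kernel of $\theta:W(S^\flat)\to S$ (see \cite[\S3]{BMS}). The formula defining $\psi$, applied to the $\mathbf u_j$, therefore gives an element $\phi\in S$ such that $\psi(P)=\{y(\phi)\mid y\in\Omega\}$ and $y_0(\phi)=0$. It is nonzero, and it is a limit of elements $\phi'\in\overline R$ with $y_0(\phi')=0$ and $|\phi'|_{\mathrm{sp}}=|\phi|_{\mathrm{sp}}=|\lambda|$ for some $\lambda\in C^\times$. As $\psi(P)$ is a group, it is enough to show that every element of $\lambda\OC$ is the difference of two values of $\phi'$.

Let $Q(x,Z)\in\OC\langle x\rangle[Z]$ be the minimal polynomial of $\phi'/\lambda$, with reduction $\overline Q\in\Fpbar[x,Z]$. If $\overline Q$ did not involve $x$, it would be a power of a linear polynomial by Hensel's lemma, and so a power of $Z$ because $Q(0,0)=0$. This would contradict $|\phi'/\lambda|_{\mathrm{sp}}=1$. Hence, for $w\in\OC$ outside finitely many residue classes, $Q(x,w)$ has nonconstant reduction and vanishes at a point of the disc. Such a $w$ is a value of $\phi'/\lambda$, and every element of $\OC$ is the difference of two of them.

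Finally, choose $k$ with $p^{k+1}\OC\subset\lambda\OC\subset p^k\OC$. Since $F'(\OC)\subset p^k\OC$, we have $\ess{F}\leq p^{-k}$. Since $p^{k+1}\OC$ lies in the closure of $F'(\OC)+T$, its image under $F^{-1}$ lies in the sum of $\OC$ and a compact set. Hence $\ess{F^{-1}}\leq p^{k+1}$.
\end{proof}

\section{An Ax--Sen--Tate theorem for operators}\label{secast}

Let $\DD$ be the ring of operators $f$ of $C$ such that $\rho f\sim f\rho$, modulo compact operators. In this section we prove the following.

\begin{theo}\label{ast}
\begin{enumerate}
\item If $f$ is an operator of $C$ and $\ess{\rho f-f\rho}\leq p^{-n}$, then there is a Colmez operator $F$ such that $\ess{f-F}\leq p^{29-n}$.
\item The ring $\DD$ is a skew field in which the Colmez operators are dense. Every nonzero $f\in\DD$ has index $0$ and satisfies $\ess{f}\ess{f^{-1}}\leq p$.
\end{enumerate}
\end{theo}

The proof takes place modulo $p^n$. An additive map between Galois modules is called \emph{smooth} if it commutes with some open subgroup of $G_K$.

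\begin{lemm}\label{gen}
Let $L$ be a finite extension of $K$, and let $\OO_L$ act on the group $E=H^1(G_L,\Hom(\OC,\mu_{p^n}))$ through its action on $\OC$. Then $p^6E\subset\OO_L\cdot\kappa$.
\end{lemm}

\begin{proof}
We may assume that $n>6$. By Tate duality, applied to the finite submodules of $\OC/p^n$, the module $E$ is the Pontryagin dual of $H^1(G_L,\OC/p^n)$. Hence $p^3E$ is dual to $p^3H^1(G_L,\OC/p^n)$, and is cyclic by Proposition \ref{coh}. Let $x$ be a generator of it, so that $p^{n-3}x=0$, and write $p^3\kappa=bx$ with $b\in\OO_L$.

If $p^{n-3}\kappa$ were zero in $E$, then $\exp(p^2y)^{p^{n-3}}$ would be a $p^n$-th power in $L$ for every $y\in\OO_L$. This would give $p^{-1}\OO_L\subset\Lambda_L$, contradicting Lemma \ref{vol}. Hence $p^{n-6}bx\neq0$, so that $v(b)<3$ and $p^3x\in\OO_L\cdot\kappa$.
\end{proof}

\begin{prop}\label{smooth}
If $f:\OC\to\OC/p^n$ is additive and smooth, then $p^{10}f$ is multiplication by $p^{10}f(1)$.
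\end{prop}

\begin{proof}
Every element of $\OC/p^n$ is the class of an algebraic integer. Let $y$ be an algebraic integer. Choose $L$ so that $y\in\OO_L$, so that $f$ commutes with $G_L$, and so that $f(1)$ and $f(y)$ are the classes of elements $w_1$ and $w_y$ of $\OO_L$.

Let $a\in\OO_L$. The map $af$ commutes with $G_L$, so $g\mapsto\kappa_g\circ af$ is a cocycle of $G_L$ with values in $\Hom(\OC,\mu_{p^n})$. By Lemma \ref{gen}, there is $\lambda\in\OO_L$ such that $p^6\kappa\circ af$ and $\kappa\circ\lambda$ are cohomologous. Evaluating them at $1$ and at $y$ gives two equalities of Kummer classes in $L^\times/(L^\times)^{p^n}$. After taking logarithms, these read
\[ p^8aw_1-p^2\lambda\in p^n\Lambda_L\quad\text{and}\quad p^8aw_y-p^2\lambda y\in p^n\Lambda_L. \]
Eliminating $\lambda$, we get $p^{8-n}(w_y-yw_1)\,a\in\Lambda_L+y\Lambda_L$. This holds for every $a\in\OO_L$, and Lemma \ref{vol} gives $v(w_y-yw_1)\geq n-10$.
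\end{proof}

We say that a $1$-cocycle with values in $\Hom(\OC,\OC/p^n)$ is \emph{finite} if it has values in $\Hom(\OC,T)$ for some finite subgroup $T$ of $\OC/p^n$.

\begin{lemm}\label{fin}
Let $\eta$ be a finite cocycle of an open subgroup of $G_K$. There are $z\in\atwo\otimes\OC$ and an additive map $h:\OC\to\OC/p^n$ with finite image such that, on some open subgroup, $p^7\xi\eta=\partial(\Phi_z+\xi h)$ in $\Hom(\OC,\atwo/p^n)$.
\end{lemm}

\begin{proof}
After enlarging $T$, we may assume that it has a basis $t_1,\dots,t_r$ over $\ZZ/p^n$. Restrict $\eta$ to a group $G_L$ which fixes $T$, $\mu_{p^n}$ and $\xi$ modulo $p^n$. Then $\eta=\sum_jt_j\eta_j$, where the $\eta_j$ are cocycles with values in $\Hom(\OC,\ZZ/p^n)$. By Lemma \ref{gen}, we have $p^6\eta_j=\kappa\circ\alpha_j+\partial h_j$ with $\alpha_j\in\OO_L$ and $h_j\in\Hom(\OC,\ZZ/p^n)$. Choose $b_j\in\atwo$ such that $(\zeta_p-1)\theta(b_j)\equiv pt_j\bmod p^n$. By \eqref{dphi}, we can take $z=\sum_jb_j\otimes\alpha_j$ and $h=p\sum_jt_jh_j$.
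\end{proof}

\begin{lemm}\label{nonsplit}
If $\Psi:\OC\to\atwo/p^n$ is additive and smooth, and if $\theta\circ\Psi$ is multiplication by $\delta\in\OC/p^n$, then $p^{10}\delta=0$.
\end{lemm}

\begin{proof}
For $a\in\ainf$, the map $x\mapsto\Psi(\theta(a)x)-a\Psi(x)$ is smooth and has values in $\xi\cdot\OC/p^n$. Put $D(a)=p^{10}(\Psi(\theta(a))-a\Psi(1))$. Proposition \ref{smooth} gives
\[ p^{10}\bigl(\Psi(\theta(ab))-a\Psi(\theta(b))\bigr)=bD(a)\quad\text{for all }b\in\ainf, \]
so that $D(ab)=bD(a)+aD(b)$. Thus $D$ is a derivation of $\ainf$ into a module killed by $p^n$. It is zero, because $\ainf/p^n$ is additively generated by Teichm\"uller elements, which are $p^n$-th powers. Since $D(\xi)=-p^{10}\xi\delta$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ast}]
Multiplying $f$ by $p^m$ replaces $n$ by $n+m$, so we may assume that $f(\OC)\subset\OC$ and $n\geq1$. The hypothesis says that $\partial f$ modulo $p^n$ is a finite cocycle of an open subgroup. Lemma \ref{fin} gives $z$ and $h$ such that
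\[ \Psi=p^7\xi f-\Phi_z-\xi h:\OC\to\atwo/p^n \]
is smooth. By Lemma \ref{nonsplit}, we have $p^{12}\delta(z)=p^n\beta$ for some $\beta\in\OC$. The element $z'=p^{12}z-p^n\otimes\beta$ satisfies $\delta(z')=0$, and
\[ p^{12}\Psi=\xi\cdot(p^{19}f-F_{z'}-p^{12}h). \]
By Proposition \ref{smooth}, there is $\lambda\in\OC$ such that $p^{29}f\equiv p^{10}F_{z'}+\lambda+p^{22}h\bmod p^n$. As $h$ has finite image, $F=p^{-29}(p^{10}F_{z'}+\lambda)$ satisfies (1).

The Colmez operators belong to $\DD$ by Proposition \ref{fl}, and they are dense in it by (1). Given a nonzero $f\in\DD$, choose such an operator $F$ with $\ess{f-F}\leq p^{-2}\ess{f}$. Then $\ess{F}=\ess{f}$. Proposition \ref{fl} and Lemma \ref{essn} show that $f$ is Fredholm of index $0$ and that $\ess{f}\ess{f^{-1}}\leq p$. Finally $\rho f^{-1}-f^{-1}\rho\sim f^{-1}(f\rho-\rho f)f^{-1}\sim0$.
\end{proof}

\begin{rema}
Letting $n$ tend to infinity in Proposition \ref{smooth}, we recover Fontaine's theorem that the endomorphism ring of $C$ in $\bangk$ is $K$.
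\end{rema}

\section{The category of quasi $\Cp$-representations}\label{secmain}

Recall that $N\geq31$ is fixed. A germ $a$ from $C^d$ to itself is \emph{close to $\rho$} if $\ess{a-\rho}\leq p^{-N}$. A \emph{chart} of $X\in\bangk$ is a Fredholm operator $F:X\to C^d$ such that $F\rho_XF^{-1}$ is close to $\rho$. This section is devoted to the following theorem.

\begin{theo}\label{main}
\begin{enumerate}
\item Every morphism of $\qcp$ has closed image, and its kernel and cokernel belong to $\qcp$.
\item The category $\qcp$ contains $\prcp$, and is stable under extensions in $\bangk$ and under tensor products with finite dimensional representations. If $X\in\qcp$, then every continuous action $\rho'$ on $X$ with $\sup_g\|\rho'(g)-\rho_X(g)\|$ small enough defines an object of $\qcp$.
\item Every $X\in\qcp$ has a chart $F:X\to C^d$. The integers $\dim X=d$ and $\haut X=\ind F$ do not depend on the chart and are additive on exact sequences. On $\prcp$ they are Fontaine's dimension and height.
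\item If $X\in\qcp$, then $H^i(G_K,X)$ is finite dimensional for all $i$, and is zero for $i\geq3$.
\end{enumerate}
\end{theo}

We need three preliminary results.

\begin{lemm}\label{chart}
An object of $\bangk$ is a quasi $\Cp$-representation if and only if it has a chart.
\end{lemm}

\begin{proof}
Let $Z\subset X^0/p^N\times(\OC/p^N)^d$ be as in the definition. The first projection of $Z$ has finite index in the free $\ZZ/p^N$-module $X^0/p^N$, so it contains a direct summand of finite index. Lift this summand to $Z$, project to $(\OC/p^N)^d$, extend by zero, and lift the result to a $\Zp$-linear map $F:X^0\to\OC^d$. Then $F(x)-y$ takes finitely many values for $(x,y)\in Z$. In the same way we get $E:\OC^d\to X^0$ such that $E(y)-x$ takes finitely many values on $Z$. As $Z$ is $U$-stable and its projections have finite cokernels, the germs $EF-1$, $FE-1$ and $F\rho_X-\rho F$ have essential norm $\leq p^{-N}$. By Lemma \ref{essn}, $F$ is Fredholm and $\ess{F^{-1}}\leq1$. It is therefore a chart.

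Conversely, let $F$ be a chart and put $E=F^{-1}$. Let $X^1$ be the sum of $E(\OC^d)$ and a lattice that $F$ maps into $\OC^d$. For the lattice $X^1$, the germs $E$, $F$ and $\rho_X\sim E(F\rho_XE)F$ have essential norm $\leq1$. For $U$ small enough, $X^1$ therefore has finite index in the $U$-stable lattice $X^0=\sum_{g\in U}gX^1$. With respect to $X^0$ we have $\ess{F}\leq1$ and $\ess{F\rho_X-\rho F}\leq p^{-N}$. After shrinking $U$, there is thus a finite $U$-stable subgroup $T$ of $C^d/p^N\OC^d$ which contains the images of $F(p^NX^0)$ and of $(Fg-gF)(X^0)$ for $g\in U$. The group
\[ Z=\{(x,y)\in X^0/p^N\times(\OC/p^N)^d\mid F(x)-y\in T\} \]
is $U$-stable. Its first projection has finite kernel, and it has finite cokernel because $\ess{F}\leq1$. Its second projection has finite kernel and cokernel because $E(\OC^d)\subset X^0$ and because $EF-1$ and $FE-1$ have finite rank.
\end{proof}

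In the next proposition, the point is that the conclusion involves the same $N$ as the hypothesis.

\begin{prop}\label{gauss}
Let $a$ and $b$ be germs on $C^d$ and $C^{d'}$ which are close to $\rho$, and let $j:C^d\to C^{d'}$ be an operator such that $ja\sim bj$. There are an integer $r$ and Fredholm operators $P$ of $C^d$ and $Q$ of $C^{d'}$, both of index $0$, such that:
\begin{enumerate}
\item $QjP\sim\diag(1_r,0)$;
\item the lower right blocks of $P^{-1}aP$ and of $QbQ^{-1}$, of sizes $d-r$ and $d'-r$, are close to $\rho$.
\end{enumerate}
\end{prop}

\begin{proof}
We argue by induction on $d$. If $j\sim0$, we take $r=0$, $P=1$ and $Q=1$. Otherwise, we have $\ess{\rho j-j\rho}\leq p^{-N}\ess{j}$. Theorem \ref{ast}, applied to each entry, gives a matrix $J$ over $\DD$ with $\ess{j-J}\leq p^{-2}\ess{j}$.

Let $\DD^0$ be the unit ball of $\DD$. For $x\in\DD^\times$, the inequality $\ess{x}\ess{x^{-1}}\leq p$ shows that $x\in\DD^0$ or $x^{-1}\in\DD^0$. By Proposition \ref{smith}, there are products $P_0$ and $Q_0$ of permutation matrices and elementary matrices over $\DD^0$ such that $Q_0JP_0$ is diagonal, with an entry of maximal norm in position $(1,1)$. These matrices have index $0$. They and their inverses have essential norm $1$ and commute with $\rho$ up to $\sim$, so that $P_0^{-1}aP_0$ and $Q_0bQ_0^{-1}$ are still close to $\rho$. We may therefore assume that $J$ itself has this form.

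Write everything in blocks along $C^d=C\oplus C^{d-1}$ and $C^{d'}=C\oplus C^{d'-1}$. By Theorem \ref{ast} and Lemma \ref{essn}, the operator $j_{11}$ is Fredholm of index $0$ and $\ess{j_{11}^{-1}}\leq p/\ess{j}$. Hence $u=j_{11}^{-1}j_{12}$ and $w=j_{21}j_{11}^{-1}$ have essential norm $\leq1$. Put
\[ P_1=\begin{pmatrix}1&-u\\0&1\end{pmatrix}\quad\text{and}\quad Q_1=\begin{pmatrix}j_{11}^{-1}&0\\-w&1\end{pmatrix}. \]
Then $Q_1jP_1\sim\diag(1,j')$ with $j'=j_{22}-j_{21}u$. Up to $\sim$, the lower right blocks of $P_1^{-1}aP_1$ and $Q_1bQ_1^{-1}$ are
\[ a'=a_{22}-a_{21}u\quad\text{and}\quad b'=b_{22}-wb_{12}. \]
They are close to $\rho$, because $a_{21}$ and $b_{12}$ have essential norm $\leq p^{-N}$. The lower right block of the relation $Q_1jaP_1\sim Q_1bjP_1$ reads $j'a'\sim b'j'$. The induction hypothesis gives operators $P'$ and $Q'$ for $j'$, and we take $P=P_1\diag(1,P')$ and $Q=\diag(1,Q')Q_1$.
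\end{proof}

\begin{prop}\label{cpt}
Let $k:C^m\to Y$ be a compact operator, let $a$ be a germ on $C^m$ which is close to $\rho$, and let $b$ be a germ on $Y$ with $b_1=1$. If the operators $ka_g-b_gk$ have values in a fixed finite dimensional subspace of $Y$, then $k$ has finite rank.
\end{prop}

\begin{proof}
There is a finite set $S$ such that $(a_g-g)(\OC^m)\subset S+p^2\OC^m$ for $g$ near $1$. Let $T\subset Y$ be a finite dimensional subspace which contains $k(S)$ and the given subspace, and let $\bar k:C^m\to Y/T$ be the induced map. For $x\in\OC^m$ and $g$ near $1$, we have
\[ \|\bar k(gx-x)\|\leq\max\bigl(p^{-2}\|\bar k\|,\ \|(b_g-1)k\|\bigr). \]
Since $k$ is compact, and the bounded family $b_g$ tends to $1$ pointwise, $\|(b_g-1)k\|\to0$ as $g\to1$. Applying Corollary \ref{coinv} to smaller and smaller subgroups gives $p^{-1}\|\bar k\|\leq p^{-2}\|\bar k\|$. Hence $\bar k=0$.
\end{proof}

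\begin{proof}[Proof of Theorem \ref{main}]
We use Lemma \ref{chart} throughout. Let us prove (1). Let $\phi:X\to Y$ be a morphism, and let $F_X:X\to C^d$ and $F_Y:Y\to C^{d'}$ be charts. Apply Proposition \ref{gauss} to $j=F_Y\phi F_X^{-1}$, $a=F_X\rho_XF_X^{-1}$ and $b=F_Y\rho_YF_Y^{-1}$. With $F=P^{-1}F_X$ and $F'=QF_Y$, we have $F'\phi F^{-1}\sim\diag(1_r,0)$.

Let $\iota:C^r\to X$ be the restriction of $F^{-1}$ to the first $r$ coordinates, and let $q:Y\to C^r$ be given by the first $r$ coordinates of $F'$. Since $q\phi\iota\sim1$, there is an operator $w\sim1$ of $C^r$ such that $w(q\phi\iota)w=w$. The operator $\psi=\iota wq$ satisfies $\psi\phi\psi=\psi$. Hence $\pi=1-\psi\phi$ and $\pi'=1-\phi\psi$ are projections of $X$ and $Y$, with $\phi\pi=\pi'\phi$ and
\[ F\pi F^{-1}\sim\diag(0,1_{d-r}),\qquad F'\pi'F'^{-1}\sim\diag(0,1_{d'-r}). \]
Put $X_2=\pi X$ and $Y_2=\pi'Y$. The map $\phi$ is the direct sum of an isomorphism $\ker\pi\to\ker\pi'$, whose inverse is induced by $\psi$, and of an operator $k:X_2\to Y_2$. The operator $k$ is compact, because $\phi\pi\sim0$.

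Consider the germs $\alpha=\pi\rho_X|_{X_2}$ and $\beta=\pi'\rho_Y|_{Y_2}$. Since $\phi$ is equivariant, $k\alpha_g=\beta_gk$ for all $g$. The last coordinates of $F$ and $F'$ give Fredholm operators $F_2:X_2\to C^{d-r}$ and $F_2':Y_2\to C^{d'-r}$. By (2) of Proposition \ref{gauss}, the germs $F_2\alpha F_2^{-1}$ and $F_2'\beta F_2'^{-1}$ are close to $\rho$. The operator
\[ (kF_2^{-1})(F_2\alpha_gF_2^{-1})-\beta_g(kF_2^{-1})=k(F_2^{-1}F_2-1)\alpha_gF_2^{-1} \]
has values in a fixed finite dimensional space. By Proposition \ref{cpt}, $kF_2^{-1}$ has finite rank, and therefore so does $k$.

It follows that $\phi(X)=\ker\pi'\oplus k(X_2)$ is closed. The kernel of $\phi$ has finite codimension in $X_2$, and $g$ acts on it by $\alpha_g$, so the restriction of $F_2$ is a chart of it. The cokernel of $\phi$ is $Y_2/k(X_2)$, with the action induced by $\beta$, so the composite of $F_2'$ with a section of $Y_2\to Y_2/k(X_2)$ is a chart of it. This proves (1).

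We turn to (2) and (3). Given two charts of $X$, apply the above to $\phi=1$. The operator $j$ is then Fredholm, which forces $r=d=d'$ and $\ind j=0$. Hence $\dim X$ and $\haut X$ are well defined. If $X/V_1\simeq C^d/V_2$, compose $X\to C^d/V_2$ with a section $C^d/V_2\to C^d$. The resulting operator $F$ satisfies $F\rho_X\sim\rho F$, so it is a chart. Its index is $\dim_{\Qp}V_1-\dim_{\Qp}V_2$, which is Fontaine's height.

Let $0\to X'\to X\to X''\to0$ be exact in $\bangk$, and let $F'$ and $F''$ be charts of $X'$ and $X''$. Choose a splitting of Banach spaces and let $c$ be the upper right block of $\rho_X$. If $F=\diag(p^mF',F'')$, then the upper right block of $F\rho_XF^{-1}$ is $p^mF'cF''^{-1}$. Hence $F$ is a chart for $m$ large. This proves stability under extensions, and the additivity of $\dim$ and $\haut$. If $V$ is a representation of finite dimension $h$ and $F$ is a chart of $X$, then $F^{\oplus h}$ is a chart of $V\otimes X$, because $\rho_V(g)\to1$ in norm as $g\to1$. Lastly, a chart of $X$ remains a chart for every action near enough to $\rho_X$.

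It remains to prove (4). Take $U$ and $X^0$ as in the definition. Finite $U$-modules have finite cohomology, so $p^3H^i(U,X^0/p^N)$ is finite by Proposition \ref{coh}. If $M=H^i(U,X^0)$, then $M/p^NM$ embeds in $H^i(U,X^0/p^N)$, and hence $p^3M/p^4M$ is finite. By Lemma \ref{nak}, $p^3M$ is finitely generated, so $H^i(U,X)=M[1/p]$ is finite dimensional. For $i\geq3$ we have $M=pM$, so that $M=0$. Since $H^i(G_K,X)$ embeds in $H^i(U,X)$, the theorem is proved.
\end{proof}

\begin{rema}
By (3), an object has dimension $0$ if and only if it is finite dimensional over $\Qp$, and its height is then its dimension over $\Qp$. For example, an injective morphism between two objects of $\qcp$ with the same dimension and the same height is an isomorphism. This applies to arbitrary successive extensions in $\bangk$ of the spaces $X^0(W)$ and $X^1(W)$ of \cite{Be09}, and to their small deformations.
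\end{rema}

\section{Deformations of $\Cp$}\label{secdef}

Let $K_\infty$ be the cyclotomic $\Zp$-extension of $K$ and let $H=G_{K_\infty}$. Choose $\gamma$ such that $G_K=H\rtimes\gamma^{\Zp}$, and let $\nu:G_K\to\Zp$ be the character with kernel $H$ such that $\nu(\gamma)=1$. Let $\EE$ be the Banach algebra of operators of $C$ which commute with $H$. It contains $K$, and $b\mapsto\gamma(b)$ is an isometric automorphism of it.

If $A\in\Mat_d(\EE)$ has norm $<1$, then the operator $\gamma_A=(1+A)\gamma$ of $C^d$ conjugates the action of $H$ in the same way as $\gamma$ does. Moreover $\gamma_A-1$ is locally nilpotent on $(\OC/p)^d$, and so on every $(\OC/p^n)^d$. Together with the usual action of $H$, it therefore defines a continuous action $\rho_A$ of $G_K$ on $C^d$, with $\|\rho_A(g)-\rho(g)\|\leq\|A\|$. We call this representation $C_A$. If $\|A\|\leq p^{-N}$, the identity is a chart, so that $C_A\in\qcp$ has dimension $d$ and height $0$.

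\begin{theo}\label{def}
The subspace $(\gamma-1)\EE$ of $\EE$ is closed. Let $\TT$ be a closed complement of it which is stable under left and right multiplication by $K$. Then $\TT\simeq\Ext^1_{\bangk}(C,C)$, this space is not separable, and there is $0<\eps\leq p^{-N}$ such that:
\begin{enumerate}
\item if $\rho'$ is a continuous action of $G_K$ on $C^d$ with $\|\rho'(g)-\rho(g)\|\leq\eps^2$ for all $g$, then $(C^d,\rho')\simeq C_A$ for some $A\in\Mat_d(\TT)$ of norm $\leq\eps$;
\item if $A\in\Mat_d(\TT)$ and $B\in\Mat_{d'}(\TT)$ have norm $\leq\eps$, then
\[ \Hom_{\bangk}(C_A,C_B)=\{\Lambda\in\Mat_{d'\times d}(K)\mid\Lambda A=B\Lambda\}; \]
\item the $C_A$ with $A\in\TT$ of norm $\leq\eps$ fall into $2^{\aleph_0}$ almost isomorphism classes.
\end{enumerate}
\end{theo}

Once $(\gamma-1)\EE$ is known to be closed, such a complement exists, because $K\otimes_{\Qp}K$ is a finite product of $p$-adic fields. Fix a $K$-linear projection $\operatorname{pr}:C\to K$ with $\operatorname{pr}(\OC)=\OO_K$, and let $\EE'=\{b\in\EE\mid\operatorname{pr}(b(1))=0\}$. Then $\EE=K\oplus\EE'$ and $(\gamma-1)\EE=(\gamma-1)\EE'$.

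\begin{lemm}\label{gap}
If $b\in\EE'$, then $\|b\|\leq p^{10}\|\gamma(b)-b\|$.
\end{lemm}

\begin{proof}
Suppose that $\|b\|=1$ and $\gamma(b)\equiv b\bmod p^{11}$. By continuity, $b$ commutes with $G_K$ modulo $p^{11}$. Proposition \ref{smooth} shows that $b$ is multiplication by $b(1)$ modulo $p$. By Ax's theorem $b(1)\in K+p^9\OC$, and $\operatorname{pr}(b(1))=0$ gives $b(1)\in p^9\OC$. Hence $\|b\|<1$, a contradiction.
\end{proof}

We shall average over $H$ by Tate's method. Let $H=H_0\supset H_1\supset\cdots$ be a basis of open normal subgroups of $H$, with fixed fields $M_i$. Tate's result on traces, recalled in \S\ref{prelim}, provides $\alpha_i\in M_i$ such that $\alpha_0=1$, $\operatorname{Tr}_{M_{i+1}/M_i}\alpha_{i+1}=\alpha_i$ and $v(\alpha_{i+1})\geq v(\alpha_i)-2^{-i-1}$. If $X\in\bangk$ and $f:X\to C^d$ is an operator, put
\[ f^\natural(x)=\lim_{i\to\infty}\sum_{h\in H/H_i}h(\alpha_i)\cdot hf(h^{-1}x). \]
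The limit exists and is independent of the coset representatives, because $h\mapsto hf(h^{-1}x)$ is uniformly continuous and $v(\alpha_i)\geq-1$. The operator $f^\natural$ commutes with $H$. Since $\sum_hh(\alpha_i)=1$, we have $\|f^\natural-f\|\leq p\sup_{h\in H}\|h(f)-f\|$, and $f^\natural(x)=f(x)$ whenever $hf(h^{-1}x)$ does not depend on $h$.

Our examples come from the maximal unramified extension $\Qp^{\mathrm{nr}}$. Let $\Sigma=\Gal(\Qp^{\mathrm{nr}}/\Qp)$ and $W=W(\Fpbar)$. Fix a $W$-linear projection $\pi:\OC\to W$, and for $\sigma\in\Sigma$ put $f_\sigma=p\,(\sigma\circ\pi)^\natural\in\EE$. As $\Sigma$ is abelian, we have
\[ \|f_\sigma\|\leq1,\qquad f_\sigma(1)=p,\qquad f_\sigma(ax)=\sigma(a)f_\sigma(x)\quad\text{for }a\in W. \]
Let $e:\Sigma\to\{0,1\}$ be a locally constant function, which factors through $\Gal(M/\Qp)$ for some finite unramified $M$. There is a unique idempotent $\sum_ia_i\otimes b_i\in\OO_M\otimes_{\Zp}\OO_M$ such that $\sum_ia_i\sigma(b_i)=e(\sigma)$ for all $\sigma$, and it is fixed by $G_K$. If $f$ is an additive map from $\OC$ to one of the $W$-algebras $C$, $\OC/p^n$ or $\atwo/p^n$, we set
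\[ (e*f)(x)=\sum_ia_if(b_ix). \]
The operation $e*$ is idempotent, does not increase norms, and commutes with $G_K$, with $\theta$ and with multiplication by $\xi$. If $f$ is $\sigma$-semilinear over $W$, then $e*f=e(\sigma)f$.

\begin{lemm}\label{invis}
If $e(1)=0$ and $\eta$ is a finite cocycle of $G_K$, then $p^{17}e*\eta$ is a coboundary in $\Hom(\OC,\OC/p^n)$.
\end{lemm}

\begin{proof}
Take $z$ and $h$ as in Lemma \ref{fin}. Since $\theta\circ(\Phi_z+\xi h)$ is $W$-linear and $e(1)=0$, we have $e*(\Phi_z+\xi h)=\xi f$ for some $f:\OC\to\OC/p^n$. The cocycle $\eta'=p^7e*\eta-\partial f$ vanishes on an open normal subgroup, so its values are smooth maps. By Proposition \ref{smooth}, the values of $p^{10}\eta'$ are $W$-linear, and they are therefore killed by $e*$. This gives $p^{17}e*\eta=\partial(p^{10}e*f)$.
\end{proof}

\begin{prop}\label{many}
If $k$ is large enough, then for every $\sigma_0\in\Sigma$ there are at most countably many $\sigma\in\Sigma$ such that $C_{p^kf_\sigma}$ is almost isomorphic to $C_{p^kf_{\sigma_0}}$.
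\end{prop}

\begin{proof}
The class of $\nu$ in $H^1(G_K,C)$ is nonzero. By Proposition \ref{coh}, for all large $k$ we have $p^{48}\nu\notin p^kH^1(G_K,\OC)$, that is to say that $p^{48}\nu$ is not a coboundary in $\OC/p^k$. Fix such a $k\geq31$.

Write the action on $C_{p^kf_\sigma}$ as $\rho_\sigma(g)=(1+p^k\eta^\sigma_g)\rho(g)$. Modulo $p^k$, the family $\eta^\sigma$ is a cocycle, and $\eta^\sigma_g\equiv\sum_{i=0}^{m-1}\gamma^i(f_\sigma)$ for $g\in H\gamma^m$ and $m\geq0$. By continuity, for every $g$ the map $\eta_g^\sigma$ is $\sigma$-semilinear modulo $p^k$, and $\eta^\sigma_g(1)\equiv p\nu(g)$.

Suppose that the statement fails for $\sigma_0$. For uncountably many $\sigma\neq1$, lifting an almost isomorphism gives a Fredholm operator $j_\sigma$ of $C$ such that the $j_\sigma\rho_\sigma(g)-\rho_{\sigma_0}(g)j_\sigma$, for $g\in G_K$, have values in a fixed finite dimensional space. We normalize it by $\ess{j_\sigma}=1$, so that $\ess{\rho j_\sigma-j_\sigma\rho}\leq p^{-k}$. By Theorem \ref{ast}, $j_\sigma$ is at essential distance $\leq p^{29-k}$ from a Colmez operator. In particular $\ess{j_\sigma^{-1}}\leq p$. Since the space of Colmez operators is separable, two of our indices $\sigma\neq\tau$ satisfy $\ess{j_\sigma-j_\tau}\leq p^{29-k}$.

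By Lemma \ref{essn}, $j_\tau^{-1}j_\sigma$ differs by an operator of finite rank from $j=1+p^{k-30}b$, where $\|b\|\leq1$. The operators $j\rho_\sigma(g)-\rho_\tau(g)j$, for $g\in G_K$, then send $\OC$ into a fixed compact set. Compose them on the right with $\rho(g)^{-1}$, divide by $p^{k-30}$ and reduce modulo $p^k$. We find that
\[ \eta=p^{30}(\eta^\sigma-\eta^\tau)-\partial b \]
is a finite cocycle of $G_K$ with values in $\Hom(\OC,\OC/p^k)$. Choose $e$ such that $e(\sigma)=1$ and $e(\tau)=e(1)=0$. Then $e*\eta=p^{30}\eta^\sigma-\partial(e*b)$, and Lemma \ref{invis} shows that $p^{47}\eta^\sigma$ is a coboundary. Evaluating at $1\in\OC$, we see that $p^{48}\nu$ is a coboundary in $\OC/p^k$. This contradicts the choice of $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{def}]
By Lemma \ref{gap}, the map $\gamma-1:\EE'\to\EE$ is injective with closed image. There is therefore a power $c\geq p^N$ of $p$ such that every matrix $f$ over $\EE$ can be written uniquely as
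\begin{equation}\label{dec}
f=(\gamma-1)b+B,\qquad\text{with}\quad\max(\|b\|,\|B\|)\leq c\|f\|,
\end{equation}
where $b$ has entries in $\EE'$ and $B$ has entries in $\TT$. We take $\eps=1/(pc)$.

Let $X$ be an extension of $C$ by $C$ in $\bangk$. If $f:X\to C$ is a continuous linear retraction, then $f^\natural$ is an $H$-equivariant one. In the resulting splitting, $\gamma$ acts by $\left(\begin{smallmatrix}1&a\\0&1\end{smallmatrix}\right)\gamma$ with $a\in\EE$, and changing the splitting changes $a$ by an arbitrary element of $(\gamma-1)\EE$. Every $a$ of norm $<1$ occurs, by the construction of the $C_A$, and so every $a$ occurs after rescaling. Hence $\Ext^1_{\bangk}(C,C)\simeq\EE/(\gamma-1)\EE\simeq\TT$. Let $\sigma\neq\tau$. Applying a suitable $e*$ and evaluating at $1$, we see that the distance from $f_\sigma-f_\tau$ to $(\gamma-1)\EE$ is at least the distance from $p$ to $(\gamma-1)C^H$. The latter is positive, since Tate's normalized trace $C^H\to K$ is continuous \cite[\S3]{Ta67}. As $\Sigma$ is uncountable, $\TT$ is not separable.

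Let us prove (1). The average of the identity $(C^d,\rho')\to(C^d,\rho)$ is $H$-equivariant and at distance $\leq p\eps^2$ from the identity. After conjugating by it, we may assume that $\rho'=\rho$ on $H$. Then $\rho'(\gamma)\rho(\gamma)^{-1}$ commutes with $H$, so that $\rho'=\rho_A$ with $A\in\Mat_d(\EE)$ and $\|A\|\leq p\eps^2$. For $b\in\Mat_d(\EE')$ and $B\in\Mat_d(\TT)$ of norm $\leq\eps$, the operator $1+b$ is an isomorphism $C_A\to C_B$ if and only if $(1+b)(1+A)=(1+B)(1+\gamma(b))$, that is to say
\[ (\gamma-1)b+B=A+bA-B\gamma(b). \]
Consider the map which sends $(b,B)$ to the decomposition \eqref{dec} of the right hand side. It preserves the ball of radius $\eps$, because $cp\eps^2=\eps$, and on this ball it has Lipschitz constant at most $c\eps=1/p$. Its fixed point solves the equation.

For (2), a morphism $C_A\to C_B$ is a matrix $j$ over $\EE$ such that $j(1+A)=(1+B)\gamma(j)$. Write $j=\Lambda+b$, where $\Lambda$ has entries in $K$ and $b$ has entries in $\EE'$. The equation becomes
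\[ (\gamma-1)b+(B\Lambda-\Lambda A)=bA-B\gamma(b). \]
The matrix $B\Lambda-\Lambda A$ has entries in $\TT$, so \eqref{dec} gives $\|b\|\leq c\eps\|b\|$. Hence $b=0$ and $\Lambda A=B\Lambda$. The converse is clear.

Finally, take $k$ as in Proposition \ref{many} with $p^{-k}\leq\eps^2$. By (1), each $C_{p^kf_\sigma}$ is isomorphic to some $C_A$ with $A\in\TT$ of norm $\leq\eps$. Since $\Sigma$ and $\EE$ both have cardinality $2^{\aleph_0}$, this proves (3).
\end{proof}

\begin{rema}
Evaluation at $1$ shows that $K\cap(\gamma-1)\EE=0$, so one can choose $\TT$ containing $K$. The $C_A$ with $A\in\Mat_d(K)$ are then the semilinear representations in our family, and the Sen operator of $C_A$ is $\log(1+A)/\log\chi(\gamma)$, where $\chi$ is the cyclotomic character. If $K=\Qp$, then (2) says that the $C_A$, for $A$ in the ball of radius $\eps$ of $\TT$, all have endomorphism ring $\Qp$, and that there is no nonzero morphism between two different ones.
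\end{rema}

\appendix

\section{Matrices over valuation rings of skew fields}

The ring $\DD^0$ of \S\ref{secmain} is not assumed to be stable under conjugation by $\DD^\times$, so left and right divisibility have to be distinguished. The following statement is known (see \cite{Wa75} for much more general results), and we include a short proof.

\begin{prop}\label{smith}
Let $R$ be a subring of a skew field $D$ such that $x\in R$ or $x^{-1}\in R$ for every $x\in D^\times$. Every matrix over $D$ can be made diagonal by multiplying it on the left and on the right by permutation matrices and elementary matrices over $R$.
\end{prop}

\begin{proof}
If $x,y\in D$, then $xR$ and $yR$ are comparable for inclusion, and so are $Rx$ and $Ry$. Call a nonzero entry $x$ a pivot if its row is contained in $xR$ and its column is contained in $Rx$. A pivot can be used to clear its row and its column.

We argue by induction on the number of rows, and may thus assume that the matrix is diagonal except for its last row $(b_1,\dots,b_d)$. If this row is zero, we are done. Otherwise choose $k$ such that $b_kR$ contains all the $b_i$. If $b_k$ is not a pivot, then the $k$-th column contains exactly one other nonzero entry $a_k$, and $a_k\notin Rb_k$. In that case $b_k\in Ra_k$, and $a_k$ is the only nonzero entry of its row, so $a_k$ is a pivot. After clearing the row and the column of the pivot, we apply the induction hypothesis to the remaining block.
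\end{proof}

\end{document}
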